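\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fd}{\mathfrak d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sing}{\mathrm{sing}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Div}{div}
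\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Desingularization of vortex sheets over their entire lifespan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth closed vortex sheet of the 2D incompressible Euler equations is a limit of smooth thin vortex layers on any compact time interval on which it exists. The layers are exact Euler flows, and their vorticity is of order $1/\ep$ and stays within distance $O(\ep)$ of the sheet. We assume no analyticity, smallness or sign condition. The same holds for axisymmetric and helical sheets without swirl in three dimensions. In particular, smooth Euler flows can follow a vortex sheet all the way to a curvature singularity. The proof replaces the Cauchy--Kovalevskaya theorem by a polynomially bounded right inverse of the linearized equations. This inverse exists for suitably selected thicknesses, because the linearized Hamiltonian is monotone along a one-parameter family of layers.
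\end{abstract}

\maketitle

\section{Introduction}

We study the approximation of vortex sheets by smooth solutions of the incompressible Euler equations. In two dimensions these equations are
\begin{equation}\label{E.Euler}
\pd_t\omega+u\cdot\nabla\omega=0\,,\qquad u=\nabla^\perp\Delta^{-1}\omega\,,\qquad \nabla^\perp:=(-\pd_2,\pd_1)\,.
\end{equation}
A vortex sheet is a weak solution whose vorticity is a measure on a moving curve $\Gamma(t)$,
\[
\omega^{\sing}(x,t)=\int\gamma^0(\alpha)\,\delta\big(x-z(\alpha,t)\big)\dd\alpha\,.
\]
Its motion is governed by the Birkhoff--Rott equation
\begin{equation}\label{E.BR}
\pd_tz(\alpha,t)=\tfrac12(u^++u^-)\big(z(\alpha,t),t\big)\,,
\end{equation}
where $u^\pm$ are the limits of the velocity from the two sides of the curve.

The Cauchy problem for \eqref{E.BR} is locally solvable for analytic data \cite{SSBF}, and the Kelvin--Helmholtz instability makes it ill posed in Sobolev spaces \cite{CO}. Its most interesting features are not local in time. There are nontrivial global solutions \cite{DR}, and there are analytic sheets whose curvature blows up in finite time \cite{CO}, as predicted by Moore \cite{Moore79}.

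The equation is meant to describe thin layers of vorticity, so one wants to know whether its solutions are limits of such layers. This question was studied formally by Moore \cite{Moore78} and numerically by Baker and Shelley \cite{BS}. The first theorem is due to Benedetto and Pulvirenti \cite{BP}, for nearly flat patches. Caflisch, Lombardo and Sammartino \cite{CLS} treated analytic layers with exponential tails. Enciso, Fern\'andez and Meyer constructed compactly supported layers around general analytic sheets, first in the plane \cite{EFM2} and then in three dimensions \cite{EFM3}.

All these theorems hold on the short time interval furnished by a Cauchy--Kovalevskaya argument, however long the sheet itself exists. There is a good reason for this. A layer of thickness $\ep$ amplifies perturbations of wavelength comparable to $\ep$ by a factor $e^{ct/\ep}$. Analyticity in a strip of width $\rho$ only bounds these perturbations by $e^{-c'\rho/\ep}$, which is of no use once $t$ is much larger than $\rho$. Apart from steady or rigidly moving examples, we know of no result that approximates a sheet by thin layers beyond this time.

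Here we remove the restriction on the time. An informal version of our result follows, and the full statement is Theorem~\ref{T.main}.

\begin{theorem}\label{T.intro}
Let $T>0$ be arbitrary, and let $\omega^{\sing}$ be a $C^\infty$ vortex sheet on $[0,T]$, carried by finitely many disjoint closed curves in the plane or in the cylinder $\C/2\pi\Z$. For every small $\ep>0$ there is a smooth solution $\omega_\ep$ of \eqref{E.Euler} such that, for all $t\in[0,T]$ and all test functions $f$,
\[
\operatorname{supp}\omega_\ep(\cdot,t)\subset\{\dist(\cdot,\Gamma(t))\leq C\ep\}\,,\qquad |\omega_\ep|\leq\frac1\ep\,,\qquad
\big|\langle\omega_\ep(\cdot,t)-\omega^{\sing}(\cdot,t),f\rangle\big|\leq C\ep\|f\|_{C^1}\,.
\]
The analogous statement holds for the 3D Euler equations if the sheet is axisymmetric without swirl and does not meet the axis, or if it is helical without swirl in a circular pipe.
\end{theorem}

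The strength $\gamma^0$ may vanish and change sign. Where it does not vanish, planar sheets are analytic at interior times \cite{Lebeau,Wu}, but their radius of analyticity can be arbitrarily small, and we make no use of it. The theorem therefore reaches the first singularity.

\begin{corollary}\label{C.sing}
Let $\omega^{\sing}$ be a closed vortex sheet in the plane or in the cylinder which is smooth on $[0,T_*)$, with $T_*\leq\infty$. There are global smooth solutions $\omega_n$ of \eqref{E.Euler}, compactly supported in space, such that $\omega_n(\cdot,t)\to\omega^{\sing}(\cdot,t)$ in the sense of distributions for every $t<T_*$. If $\gamma^0>0$ and $T_*<\infty$, one can take $\omega_n\geq0$, and then $\omega_n(\cdot,T_*)\to\lim_{t\to T_*}\omega^{\sing}(\cdot,t)$.
\end{corollary}

In particular, the curvature singularities of Caflisch and Orellana \cite{CO} are attained as limits of smooth Euler flows.

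Two limitations should be stated. First, the initial data of the layers are selected, and they depend on the sheet over all of $[0,T]$. We do not claim that other regularizations converge for such long times. Second, we do not treat three-dimensional sheets without symmetry, for which the short-time theorem of \cite{EFM3} remains the best result we know.

The paper is organized as follows. Section~\ref{S.setup} contains the setting and the precise theorem. In Section~\ref{S.effective} we derive a system for the interfaces of a thin layer. In Section~\ref{S.solve} we state two results on its linearization and deduce the theorem from them. These results are proved in Sections~\ref{S.kernel} and~\ref{S.inverse}. Section~\ref{S.positive} deals with sheets of positive strength and with Corollary~\ref{C.sing}.

\section{Geometric setup and main result}\label{S.setup}

We treat all the geometries at once. Let $\mathcal D$ be an open subset of $\C$ or of $\C/2\pi\Z$, let $\mu,\kappa$ be smooth positive functions on $\mathcal D$, and set $\cL\psi:=\mu^{-1}\Div(\kappa^{-1}\nabla\psi)$. Let $G(x,x')$ be a symmetric fundamental solution of $\Div(\kappa^{-1}\nabla\,\cdot\,)$ which is smooth off the diagonal and has the Hadamard form $A\log|x-x'|+B$ near it, with $A,B$ smooth. We consider
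\begin{equation}\label{E.q}
\pd_tq+u\cdot\nabla q=0\,,\qquad u=\mu^{-1}\nabla^\perp\psi\,,\qquad \psi(x)=\int G(x,x')\,q(x')\,\mu(x')\dd x'\,,
\end{equation}
for compactly supported $q$. Note that $\cL\psi=q$. The following Euler flows are of this form.
\begin{enumerate}
\item Planar flows in $\C$, in the cylinder or in a smooth bounded domain. Here $\mu=\kappa=1$ and $q=\omega$.
\item Axisymmetric flows without swirl in $\R^3$ \cite{MB}. Here $\mathcal D$ is the meridian half-plane $\{r>0\}$, $\mu=\kappa=r$ and $q=\omega^\theta/r$.
\item Helical flows without swirl in a circular pipe \cite{ET}. For pitch $2\pi l$, the coefficient matrix of the elliptic operator has radial eigenvalue $l^2/(l^2+r^2)$ and angular eigenvalue $1$. It becomes scalar in the radial variable $\tilde r$ defined by $\dd\tilde r/\tilde r=(1+r^2/l^2)^{1/2}\dd r/r$.
\end{enumerate}

Let $\bS$ be a finite disjoint union of circles. A \emph{smooth vortex sheet on $[0,T]$} consists of a function $\gamma^0\in C^\infty(\bS)$ and a map $z\in C^\infty(\bS\times[0,T],\mathcal D)$. Each $z(\cdot,t)$ is required to be an embedding, with image $\Gamma(t)$, and \eqref{E.BR} must hold for the velocity
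\[
u^{\sing}:=\mu^{-1}\nabla^\perp\int_{\bS}G(\cdot,z(\alpha,t))\,\gamma^0(\alpha)\dd\alpha\,.
\]

\begin{theorem}\label{T.main}
Let $(z,\gamma^0)$ be a smooth vortex sheet on $[0,T]$. There is a constant $C$ such that, for every small $\ep>0$, equation \eqref{E.q} has a solution $q_\ep\in C^\infty(\mathcal D\times[0,T])$ with the following properties for all $t\in[0,T]$.
\begin{itemize}
\item[(i)] $|q_\ep|\leq1/\ep$, and $q_\ep(\cdot,t)$ is supported in $\mathcal T_\ep(t):=\{\dist(\cdot,\Gamma(t))\leq C\ep\}$.
\item[(ii)] On each compact subset of $\mathcal D$, the difference $u_\ep-u^{\sing}$ is $O(1)$ in $\mathcal T_\ep(t)$ and $O(\ep)$ outside $\mathcal T_\ep(t)$, uniformly in $t$.
\item[(iii)] $\big|\int q_\ep f\mu\dd x-\int_{\bS}f(z(\alpha,t))\gamma^0(\alpha)\dd\alpha\big|\leq C\ep\|f\|_{C^1}$ for all $f\in C^1(\mathcal D)$.
\end{itemize}
If $\gamma^0>0$, one can also take $q_\ep\geq0$.
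\end{theorem}

We work in moving coordinates $(s,y)\in\bS\times(-y_*,y_*)$ around $\Gamma(t)=\{y=0\}$. They are obtained from positively oriented normal coordinates by rescaling the normal variable so that $\mu\dd x=\dd s\dd y$. On $\Gamma(t)$, the principal part of $\cL$ is then
\begin{equation}\label{E.principal}
\lambda\,(\pd_y^2+\nu^2\pd_s^2)\,,\qquad \lambda=\mu|\pd_sx|^2/\kappa\,,\qquad \nu=1/(\mu|\pd_sx|^2)\,.
\end{equation}
We choose $s$ so that $\lambda$ depends only on $t$ on each component.

The velocity of the coordinate frame preserves $\dd s\dd y$ and has no net flux through any component of $\Gamma(t)$, so it has a stream function. In the new coordinates the fluid velocity is therefore $(-\pd_y\Psi,\pd_s\Psi)$, where $\Psi-\psi$ is a fixed smooth function. We write $V:=-\pd_y\Psi$. If $\gamma(s,t)\dd s$ is the circulation of the sheet and $\bar V$ is the average of the two traces of $V$ on it, then
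\begin{equation}\label{E.gamma}
\pd_t\gamma+\pd_s(\bar V\gamma)=0\,.
\end{equation}

We write $L^2H^r:=L^2(0,T;H^r(\bS))$ and $D:=-i\pd_s$. The Fourier variable is $k$, and $S^r$ is the class of symbols of order $r$ and type $(1,0)$. Constants may depend on the sheet and on $T$, but not on $\ep$.

\subsection{Sketch of the proof}

We replace the sheet by two adjacent strips in which $q=-1/\ep$ and $q=1/\ep$. They carry a triangular jet on top of the velocity jump, which keeps both thicknesses positive when $\gamma$ changes sign. The equations for the three interfaces are smooth up to $\ep=0$, at the price of losing derivatives. Their linearization at $\ep=0$ is ill posed as a Cauchy problem. It is nevertheless \emph{surjective} on $[0,T]$, by a Carleman estimate in the spirit of Calder\'on \cite{Calderon} and Nirenberg--Treves \cite{NT}. This gives approximate solutions with error $O(\ep^\infty)$.

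To correct them, we need a right inverse of the linearization at $\ep>0$ whose norm is polynomial in $1/\ep$. Low frequencies are handled by expanding in $\ep$, and high frequencies by the fact that the interfaces decouple. In the band between them, a wave can switch repeatedly between being neutral and being unstable, and resonances may occur.

We avoid resonances by selecting $\ep$, an idea that goes back to the work of Malchiodi and Montenegro \cite{MM} on elliptic concentration problems. This requires the linearized Hamiltonian to be monotone in a parameter. The source of the monotonicity is the classical fact that the Green function $(\beta^2-\pd_y^2)^{-1}$ of Rayleigh's stability equation decreases with the wave number $\beta$. This effect degenerates for long waves. We restore it by varying the speed of the jet along with $\ep$, and by making a frequency-dependent symplectic change of variables.

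\section{From Euler to an effective system for the interfaces}\label{S.effective}

We index the interfaces by $j\in\{-,0,+\}$ and set
\[
w:=(1,-2,1)\,,\qquad \one:=(1,1,1)\,,\qquad v:=\tfrac14(1,-1,1)\,,\qquad o:=(-1,0,1)\,.
\]
For the bilinear form $\sum_jw_j\eta_j\eta_j'$, the only nonzero products among $\one,v,o$ are $\sum w_jv_j=1$ and $\sum w_jo_j^2=2$. Given functions $M,N,X$ of $(s,t)$, with $M$ small and $X>|N|/2$, let
\begin{equation}\label{E.ansatz}
Y_j:=M+\ep(Nv_j+Xo_j)\,,\qquad q:=\frac1\ep\sum_jw_j\,1_{\{y<Y_j\}}\,.
\end{equation}
Thus $q=-1/\ep$ in a lower strip of width $\ep(X-N/2)$, and $q=1/\ep$ in an upper strip of width $\ep(X+N/2)$.

Write $\Psi_j$ and $V_j$ for the values of $\Psi$ and $V$ on the graph of $Y_j$. The function $q$ solves \eqref{E.q} when the graphs move with the fluid, that is, when $\pd_tY_j=\pd_s\Psi_j$. Equivalently,
\begin{equation}\label{E.eff}
\pd_t(M,N,X)+\pd_s\cF=0\,,\qquad
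\cF:=-\Big(\sum w_jv_j\Psi_j\,,\ \frac1\ep\sum w_j\Psi_j\,,\ \frac1{2\ep}\sum w_jo_j\Psi_j\Big)\,.
\end{equation}

We will use the following classical properties of potentials. They express the transmission property of the parametrix of $\cL$; see \cite{BdM} and \cite[Chapter~7, \S\S11--12]{Taylor}. We denote by $\lambda_Y$ the principal symbol of $-\cL$ at the conormal $\dd y-\pd_sY\dd s$ of the graph of $Y$. In particular $\lambda_0=\lambda$.

\begin{lemma}\label{L.potentials}
Let $Y\in C^\infty(\bS)$, with $|Y|<y_*/2$, depend smoothly on $t$ and on other parameters in a compact set.
\begin{itemize}
\item[(a)] The potential $\Phi[Y]$ generated by the indicator function of $\{-y_*<y<Y\}$ is $C^1$. It is smooth up to the graph of $Y$ from each side, jointly with the parameters. On the graph, the lower trace of $\pd_y^2\Phi[Y]$ exceeds the upper trace by $1/\lambda_Y$.
\item[(b)] The single layer potential of a density $\zeta(s)\dd s$ on the graph, evaluated at $y=Y(s)\pm\rho$ with $\rho\geq0$ small, is a pseudodifferential operator applied to $\zeta$. For $|k|\geq1$, its symbol is
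\[
-\frac{\exp(-\rho(b_1|k|\pm ib_2k))}{2b_3|k|}+\sigma^\pm(s,k,\rho)\,.
\]
Here $b_1,b_3>0$ and $b_2\in\R$ are smooth functions of $(s,t,Y,\pd_sY)$, and $(b_1,b_2,b_3)=(\nu,0,\lambda\nu)$ when $Y\equiv0$. The symbols $\rho^l\pd_\rho^n\sigma^\pm$ and their derivatives in the parameters are bounded in $S^{-2-l+n}$.
\end{itemize}
\end{lemma}

Interactions between different components of $\bS$ have smooth kernels. We include them in the remainders throughout.

\begin{lemma}\label{L.limit}
Suppose that $M,N,X$ depend smoothly on $s$, $t$, $\ep\geq0$ and possibly other parameters. Then $\cF$ and $V_j$ are smooth up to $\ep=0$, and $\nabla\Psi$ is bounded in the layer. At $\ep=0$,
\begin{equation}\label{E.limit}
V_\mp=\bar V\pm\frac N{2\lambda_M}\,,\qquad V_0=\bar V+\frac X{\lambda_M}\,,\qquad
\cF=\Big(-\Psi|_{y=M}\,,\ \bar VN\,,\ \bar VX+\frac{4X^2-N^2}{8\lambda_M}\Big)\,.
\end{equation}
Here $\Psi$ and $\bar V$ are the stream function and the mean trace of $V$ for the sheet $\{y=M\}$ with circulation $N\dd s$. They do not depend on $X$.
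\end{lemma}

\begin{proof}
We have $\ep\psi=\sum w_j\Phi[Y_j]$. Parametrize each strip by $s$ and the relative height in $[0,1]$. By Lemma~\ref{L.potentials}(a), $\ep\psi$ and $\ep\nabla\psi$ are smooth functions of these variables and of $\ep\geq0$. They vanish at $\ep=0$, because $\sum w_j=0$ and $\Phi[M]$ is $C^1$. Hence $\psi$ and $\nabla\psi$ are smooth as well. So are $(\Psi_+-\Psi_0)/\ep$ and $(\Psi_0-\Psi_-)/\ep$, since each is the mean of $\pd_y\Psi$ over a strip times $X\pm N/2$.

Likewise, on each side of the layer, $\psi$ is the restriction of a smooth function of $(x,\ep)$. At $\ep=0$ this function is the derivative of $\Phi[Y]$ at $Y=M$ in the direction $\sum w_j(Nv_j+Xo_j)=N$. This derivative is the single layer potential of $N\dd s$. Thus $V_\pm$ tend to the two traces of $V$ for the sheet.

By the jump relation for $\pd_y^2\Phi$, the limit of $V$ is an affine function of $(y-M)/\ep$ in each strip. Its slope is $1/\lambda_M$ in the lower strip and $-1/\lambda_M$ in the upper one. This gives the formulas for $V_j$. It also shows that $(\Psi_0-\Psi_+)/\ep$ and $(\Psi_--\Psi_0)/\ep$ tend to $\frac12\lambda_M(V_0^2-V_+^2)$ and $\frac12\lambda_M(V_0^2-V_-^2)$, which yields the formula for $\cF$.
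\end{proof}

At $\ep=0$, the first two equations in \eqref{E.eff} are the Birkhoff--Rott equations for a graph. They are therefore solved by $(M,N)=(0,\gamma)$. The third one is a scalar conservation law for $X$. It may develop shocks, but not before time $T$ if the jet is fast enough.

\begin{lemma}\label{L.jet}
There is a smooth family $X_p\in C^\infty(\bS\times[0,T])$, $|p|\leq1$, such that $(0,\gamma,X_p)$ solves \eqref{E.eff} at $\ep=0$ and
\[
X_p\geq1+|\gamma|\,,\qquad \pd_pX_p>0\,.
\]
\end{lemma}

\begin{proof}
Set $P:=X+\lambda\bar V$ and use $\int\dd t/\lambda$ as the time variable. The equation becomes $\pd_tP+P\pd_sP=F(s,t)$, with $F$ a fixed smooth function. Take the constant initial datum $P=\Lambda+p$, with $\Lambda$ large. The characteristics satisfy $\ddot S=F(S,t)$, so $\dot S=\Lambda+O(1)$. An integration by parts gives
\[
I(t):=\int_0^t\pd_sF(S,t')\dd t'=\int_0^t\frac1{\dot S}\Big(\frac{\mathrm d}{\mathrm dt'}F(S,t')-\pd_tF(S,t')\Big)\dd t'=O(1/\Lambda)\,.
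\]
The derivative $J$ of $S$ with respect to its initial position solves $\ddot J=\dot IJ$ with $J(0)=1$ and $\dot J(0)=0$. Hence $\dot J=IJ-\int_0^tI\dot J$, and so $J=1+O(1/\Lambda)$. The characteristics therefore do not cross, and $X_p=\Lambda+O(1)$ is smooth. Finally, $\pd_pX_p$ solves a continuity equation with initial datum $1$, so it is positive.
\end{proof}

\section{Solvability of the effective system and proof of Theorem~\ref{T.main}}\label{S.solve}

We denote perturbations of $(M,N,X)$ by $(m,g,\xi)$. The corresponding perturbation of the interfaces is
\begin{equation}\label{E.eta}
\eta=m\one+\ep(gv+\xi o)\,.
\end{equation}
Let $L_0$ be the linearization of \eqref{E.eff} at $\ep=0$ about $(0,\gamma,X_p)$. The following result is proved in Section~\ref{S.kernel}. No initial or final conditions are imposed in it.

\begin{proposition}\label{P.limit}
For every $r\geq2$, the operator $L_0$ has a bounded linear right inverse $L^2H^r\to L^2H^{r-2}$, uniformly in $|p|\leq1$. Moreover, $L_0$ maps $C^\infty(\bS\times[0,T],\R^3)$ onto itself.
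\end{proposition}

We look for a formal solution of \eqref{E.eff} of the form
\[
(M,N,X)=(0,\gamma,X_p)+\ep\sum_{n,l\geq0}\ep^np^l\,W_{nl}(s,t)\,.
\]
By Lemma~\ref{L.limit}, the coefficient of $\ep^{n+1}p^l$ in the equation is $L_0|_{p=0}W_{nl}$ plus a smooth function determined by the $W_{n'l'}$ with $n'+l'<n+l$. Proposition~\ref{P.limit} thus provides all the coefficients. By Borel's lemma we obtain a smooth family
\begin{equation}\label{E.app}
(M,N,X)=(0,\gamma,X_p)+\ep W(s,t,\ep,p)
\end{equation}
which solves \eqref{E.eff} up to an error $O((\ep+|p|)^n)$ in $C^n$, for every $n$. From now on, $Y_j$ and $V_j$ refer to this family.

The linearization of $\pd_tY_j-\pd_s\Psi_j$ about \eqref{E.app} is
\begin{equation}\label{E.L}
(\bL\eta)_i=\pd_t\eta_i+\pd_s\Big(V_i\eta_i-\frac1\ep\sum_jw_jK_{ij}\eta_j\Big)\,.
\end{equation}
Here $K_{ij}$ is the single layer potential on the graph of $Y_j$, evaluated on the graph of $Y_i$. Given a small $\ep_0>0$, we let the parameters move along the curve
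\begin{equation}\label{E.curve}
\ep=\ep_0e^a\,,\qquad p=-\delta a\,,\qquad 0\leq a\leq1\,,\qquad\text{where }\delta:=\ep_0^{1/50}\,.
\end{equation}
The main estimate, which is proved in Section~\ref{S.inverse}, is the following.

\begin{proposition}\label{P.inverse}
There is a constant $C$ with the following property. For every small $\ep_0$ there is some $a\in[0,1]$ for which $\bL$ has a linear right inverse $L^2H^2\to L^2H^2$ of norm at most $\ep^{-C}$.
\end{proposition}

\subsection{Proof of Theorem~\ref{T.main}}

Here we prove (i)--(iii). The last assertion is proved in Section~\ref{S.positive}. Since $\ep_0\leq\ep\leq e\ep_0$, it suffices to construct the solution for the parameters given by Proposition~\ref{P.inverse}. For these parameters the error of \eqref{E.app} is $O(\ep^\infty)$.

\subsubsection*{Step 1: Lagrangian form} To avoid a loss of derivatives, we parametrize each interface by fluid particles. Let $\pd_tS_j=V_j(S_j,t)$ with $S_j(\alpha,0)=\alpha$, and set $Z_j:=(S_j,Y_j(S_j,t))$. The maps $S_j$ and their inverses are smooth uniformly in $\ep$.

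Given three curves $\tilde Z$ near $Z=(Z_-,Z_0,Z_+)$, let $\cU(\tilde Z)$ be the velocity $(-\pd_y\Psi,\pd_s\Psi)$ of the corresponding layer, evaluated along these curves. Then
\[
R:=\pd_tZ-\cU(Z)=O(\ep^\infty)\quad\text{in every }C^n\,.
\]
By Lemma~\ref{L.contour}, $\cU$ is a $C^2$ map from the ball of radius $\ep^2$ about $Z(\cdot,t)$ in $H^2$ into $H^2$. Its first two derivatives are bounded by $\ep^{-C}$.

\subsubsection*{Step 2: The linear problem} We omit the index $j$ and write a perturbation of $Z$ as $Z'=b\,\pd_\alpha Z+(0,\eta\circ S)$. Since $\cU$ commutes with reparametrizations,
\[
(\pd_t-\mathrm D\cU)(b\,\pd_\alpha Z)=\pd_tb\,\pd_\alpha Z+b\,\pd_\alpha R\,.
\]
The vertical velocity on the graph of $Y$ is $V\pd_sY+\pd_s[\Psi(s,Y)]$. Linearizing this identity, we get
\[
(\pd_t-\mathrm D\cU)(0,\eta\circ S)=\big(0,(\bL\eta)\circ S\big)-\frac{[\mathrm D\cU(0,\eta\circ S)]_1}{\pd_\alpha S}\,\pd_\alpha Z\,,
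\]
where $[\,\cdot\,]_1$ denotes the first component.

Given $f=f_1\pd_\alpha Z+(0,f_2\circ S)$ in $L^2H^2$, we solve $\bL\eta=f_2$ by Proposition~\ref{P.inverse}. We then determine $b$ from the tangential component by integrating in time. The result satisfies $(\pd_t-\mathrm D\cU)Z'=f+b\,\pd_\alpha R$. The last term is $O(\ep^\infty)\|f\|_{L^2H^2}$, so a Neumann series removes it. As $\mathrm D\cU$ is bounded on $H^2$, the equation also controls $\pd_tZ'$. Hence $\pd_t-\mathrm D\cU$ has a right inverse
\[
\mathcal R:L^2H^2\to H^1(0,T;H^2)\subset C([0,T],H^2)\,,\qquad \|\mathcal R\|\leq\ep^{-C}\,.
\]

\subsubsection*{Step 3: The nonlinear problem} Consider the map
\[
Z'\mapsto\mathcal R\big(\cU(Z+Z')-\cU(Z)-\mathrm D\cU(Z)Z'-R\big)\,.
\]
For any fixed large $n$ and small $\ep$, it is a contraction of the ball of radius $\ep^n$ in $C([0,T],H^2)$. Its fixed point gives three disjoint $C^1$ curves that move with the velocity they generate. These curves define a bounded weak solution of \eqref{E.q} on $[0,T]$.

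The approximate layer satisfies (i) and (iii) by \eqref{E.ansatz} and \eqref{E.app}. It satisfies (ii) by Lemma~\ref{L.limit} and the second paragraph of its proof. The exact layer differs from it on a set of area $O(\ep^n)$, so the two velocities differ by $O(\ep^{n/2-1})$. Thus (i)--(iii) hold for the exact layer.

\subsubsection*{Step 4: Smoothing} Keep $\ep$ fixed and mollify the initial datum. Because $G$ has a logarithmic singularity, Yudovich's theory applies to \eqref{E.q} as long as the support stays in a compact subset of $\mathcal D$; see \cite{Yudovich,MB,ET}. The mollified data thus have smooth solutions. Their flows and velocities converge locally uniformly, on $[0,T]$, to those of the exact layer. A sufficiently fine mollification therefore satisfies (i)--(iii). \qed

\section{Kernel estimates}\label{S.kernel}

Since $G$ is symmetric, $K_{ij}^*=K_{ji}$. Hence \eqref{E.L} is a Hamiltonian system:
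\[
\frac{w_i}\ep(\bL\eta)_i=\frac{w_i}\ep\pd_t\eta_i+\pd_s(\cH\eta)_i\,,\qquad
\cH_{ij}:=\frac1\ep w_iV_i\,\delta_{ij}-\frac1{\ep^2}w_iw_jK_{ij}\,,\qquad\cH^*=\cH\,.
\]
We regard $\cH$ as a quadratic form, and keep the same letter when we change variables. In the variables $(m,g,\xi)$ of \eqref{E.eta}, its rows are
\begin{equation}\label{E.rows}
\cH_m=\cF_2'\,,\qquad\cH_g=\cF_1'\,,\qquad\cH_\xi=2\ep\cF_3'\,,
\end{equation}
where the prime denotes linearization about \eqref{E.app}.

\subsection{The flat layer}

We first freeze the coefficients at their values for $\ep=0$. Write $X=X_p$ and $\bar P:=\lambda\bar V$, and set
\[
y_j:=\gamma v_j+Xo_j\,,\qquad d_{ij}:=|y_i-y_j|\,,\qquad P_\mp:=\bar P\pm\gamma/2\,,\qquad P_0:=\bar P+X\,.
\]
Thus $d_{0\pm}=X\pm\gamma/2$ and $d_{+-}=2X$. For $\beta>0$, consider the Hermitian form on $\C^3$
\begin{equation}\label{E.h}
h_\beta(\eta):=\sum_jw_jP_j|\eta_j|^2+\sum_{i,j}w_iw_j\,\frac{e^{-\beta d_{ij}}}{2\beta}\,\eta_i\bar\eta_j\,.
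\end{equation}
The sums $\sum_jw_jd_{ij}$ equal $\gamma,\,2X,\,-\gamma$ for $i=-,0,+$, respectively. Moreover,
\[
\sum w_iw_jd_{ij}^2=-2\gamma^2\,,\qquad\sum w_iw_jd_{ij}^3=8X^3-6X\gamma^2\,,\qquad\sum w_iw_jo_jd_{ij}^2=-4\gamma X\,.
\]
Expanding the exponential, we find
\begin{equation}\label{E.table}
\begin{aligned}
h_\beta(\one,\one)&=-\tfrac12\gamma^2\beta-\tau\beta^2+O(\beta^3)\,,&\qquad h_\beta(v,v)&=\tfrac1{2\beta}+O(1)\,,\\
h_\beta(\one,v)&=\bar P+O(\beta)\,,& h_\beta(v,o)&=-\tfrac12\gamma+O(\beta)\,,\\
h_\beta(\one,o)&=-\gamma X\beta+O(\beta^2)\,,& h_\beta(o,o)&=2(\bar P+X)+O(\beta)\,.
\end{aligned}
\end{equation}
Here $\tau:=\frac23X^3-\frac12X\gamma^2$, and $\tau\geq\frac16$ by Lemma~\ref{L.jet}. For $U=(m,\phi,\chi)\in\C^3$, let
\[
\fh_\beta(U):=\beta^{-1}h_\beta(m\one+\beta\phi v+\beta\chi o)\,.
\]
By \eqref{E.table}, this form is smooth up to $\beta=0$, and
\begin{equation}\label{E.fh}
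\begin{aligned}
\fh_\beta(U)={}&-\tfrac12\gamma^2|m|^2+2\bar P\Re(m\bar\phi)+\tfrac12|\phi|^2\\
&+\beta\Big(-\tau|m|^2-2\gamma X\Re(m\bar\chi)+2(\bar P+X)|\chi|^2+O(|\phi||U|)\Big)+O(\beta^2|U|^2)\,.
\end{aligned}
\end{equation}

\subsection{The curved layer}

Let $\Sigma^r$ be the class of symbols $\sigma(s,k;t,\ep,p)$, smooth up to $\ep=0$, such that
\[
|\pd_\ep^n\pd_{s,t,p}^l\pd_k^j\sigma|\leq C_{nlj}\,\langle k\rangle^{r+n-j}\langle\ep k\rangle^2\,.
\]
Here $k\in\Z$ and $\pd_k$ is a difference, so an operator determines its symbol. In explicit symbols we read $|k|$ and $\sgn k$ as $1$ when $k=0$. By Taylor's formula,
\begin{equation}\label{E.divide}
\sigma\in\Sigma^r\ \text{ and }\ \sigma|_{\ep=0}=0\quad\Longrightarrow\quad\sigma/\ep\in\Sigma^{r+1}\,.
\end{equation}
From now on, $\beta:=\ep\nu|k|$.

\begin{lemma}\label{L.symbol}
In the variables $(m,g,\xi)$, the entry $\cH_{mm}$ belongs to $\Sigma^1$, the entries $\cH_{mg},\cH_{m\xi}$ belong to $\Sigma^0$, and the entries $\cH_{gg},\cH_{g\xi},\cH_{\xi\xi}$ belong to $\Sigma^{-1}$. Each of them differs by a symbol one order lower from the corresponding entry of
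\begin{equation}\label{E.frozen}
(\ep\lambda)^{-1}h_\beta\big(m\one+\ep(gv+\xi o)\big)\,.
\end{equation}
The same holds for the transposed entries. At $\ep=0$, both $\cH$ and \eqref{E.frozen} are independent of $p$, and all their entries involving $\xi$ vanish.
\end{lemma}

\begin{proof}
We have $Y_j=O(\ep)$ and $|Y_i-Y_j|=\ep(d_{ij}+O(\ep))$, with smooth errors. Substitute $\rho=|Y_i-Y_j|$ in Lemma~\ref{L.potentials}(b). A derivative in $s$, $t$ or $p$ that falls on $\rho$ produces a smooth multiple of $\rho\pd_\rho$, which preserves the order. A derivative in $\ep$ produces a multiple of $\pd_\rho$, which raises it by one. Since $\ep\leq\langle\ep k\rangle/\langle k\rangle$, the $O(\ep)$ changes in the coefficients contribute one order less. Therefore
\[
K_{ij}\in\Sigma^{-1}\,,\qquad K_{ij}+\frac{e^{-\beta d_{ij}}}{2\lambda\nu|k|}\in\Sigma^{-2}\,.
\]
By \eqref{E.limit}, we also have $\ep V_j\in\Sigma^{-1}$ and $\ep V_j-\ep P_j/\lambda\in\Sigma^{-2}$. In the variables $\eta$, this shows that
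\[
\ep^2\cH\in\Sigma^{-1}\,,\qquad \ep^2\cH-\ep\lambda^{-1}h_\beta\in\Sigma^{-2}\,.
\]

Passing to $(m,g,\xi)$ requires one division by $\ep$ for each index $m$. These divisions are covered by \eqref{E.divide}, provided that the quotients stay bounded as $\ep\to0$ for each fixed $k$. For \eqref{E.frozen}, this follows from \eqref{E.table}. For $\cH$, it follows from \eqref{E.rows} and Lemma~\ref{L.limit}, applied with the amplitude of a smooth perturbation as an extra parameter. The last assertion follows from \eqref{E.table}, \eqref{E.rows} and \eqref{E.limit}.
\end{proof}

\subsection{Proof of Proposition~\ref{P.limit}}

We write $O_r$ for any operator with symbol in $S^r$ that depends smoothly on $t$.

\subsubsection*{Step 1: Reduction to a diagonal system} Let $\bar V'$ be the variation of $\bar V$. The coordinates are orthogonal on $\Gamma(t)$, so the variation of $\lambda_M$ at $M=0$ is a multiple of $m$. By \eqref{E.limit}, at $\ep=0$ we have
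\[
\cF_2'=\bar Vg+\gamma\bar V'\,,\qquad \cF_3'=V_0\xi+X\bar V'-\frac\gamma{4\lambda}g+O_0m\,.
\]
On the other hand, Lemma~\ref{L.symbol}, together with \eqref{E.rows}, \eqref{E.table} and \eqref{E.divide}, gives
\begin{align*}
\cF_1'&=\bar Vm+\frac1{2\lambda\nu}|D|^{-1}g+O_{-1}m+O_{-2}g\,,\\
\cF_3'&=V_0\xi-\frac{\nu\gamma X}{2\lambda}|D|m-\frac\gamma{4\lambda}g+O_0m+O_{-1}g\,.
\end{align*}
Comparing the two formulas for $\cF_3'$, we obtain
\[
\bar V'=-\frac{\nu\gamma}{2\lambda}|D|m+O_0m+O_{-1}g\,.
\]

To solve $L_0(m,g,\xi)=f$ with $f\in L^2H^r$, first let $g_1\in L^2H^r$ solve $\pd_tg_1+\pd_s(\bar Vg_1)=f_2$ with zero initial datum. We then look for $g$ in the form $g=g_1-\pd_s(\gamma\ell)$. By \eqref{E.gamma}, the second equation holds if
\[
\pd_t\ell+\bar V\pd_s\ell-\ell\,\pd_s\bar V=\bar V'\,.
\]
In the unknown $\mathbf u:=(\nu m+\ell,\nu m-\ell)$, this equation and the one for $m$ become
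\begin{equation}\label{E.diag}
\mathbf L\mathbf u:=\mathbf S\mathbf u+\begin{pmatrix}\mathbf B&0\\0&-\mathbf B\end{pmatrix}\mathbf u+O_0\mathbf u=\mathbf f\in L^2H^r\,.
\end{equation}
Here $\mathbf S:=\pd_t+\bar V\pd_s+\frac12\pd_s\bar V$, and $\mathbf B$ is the symmetric part of $\frac\gamma{2\lambda}|D|$.

If $\mathbf u\in L^2H^r$, then $m\in L^2H^r$ and $g\in L^2H^{r-1}$. The third equation is then a transport equation for $\xi$ with source in $L^2H^{r-2}$. It therefore suffices to solve \eqref{E.diag} in $L^2H^r$ and in $C^\infty$.

\subsubsection*{Step 2: A Carleman estimate} By \eqref{E.gamma}, $(\pd_t+\bar V\pd_s)\gamma$ is a smooth multiple of $\gamma$. Hence $[\mathbf S,\mathbf B]$ is a smooth function times $\mathbf B$, up to $O_0$. At each time, then,
\begin{equation}\label{E.comm}
\|[\mathbf S,\mathbf B]\zeta\|_{L^2}\leq C_1(\|\mathbf B\zeta\|_{L^2}+\|\zeta\|_{L^2})\,.
\end{equation}
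This is why the zeros of $\gamma$ cause no harm.

Let $\theta(t):=\Lambda e^{(C_1+1)t}$ with $\Lambda$ large. Then $e^\theta(\mathbf S\pm\mathbf B)e^{-\theta}=\mathbf S+\mathbf K$, where $\mathbf K:=\pm\mathbf B-\dot\theta$ is symmetric and $\mathbf S$ is skew. For $\zeta\in C_c^\infty(\bS\times(0,T))$, with norms in $L^2L^2$,
\[
\|(\mathbf S+\mathbf K)\zeta\|^2=\|\mathbf S\zeta\|^2+\|\mathbf K\zeta\|^2+\langle\ddot\theta\zeta,\zeta\rangle\mp\langle[\mathbf S,\mathbf B]\zeta,\zeta\rangle\geq(\Lambda-C)\|\zeta\|^2\,.
\]
In the last step we used \eqref{E.comm}, the identity $\pm\mathbf B=\mathbf K+\dot\theta$, and the bound $\ddot\theta-C_1\dot\theta\geq\Lambda$. For large $\Lambda$ this absorbs any term that is bounded on $L^2(\bS)$, uniformly in $t$.

The operator $-\mathbf L^*$ has the same form as $\mathbf L$. So does its conjugate by
\[
\mathbf A:=\langle D\rangle^{-r}\langle\vartheta D\rangle^{-3}\,,\qquad 0\leq\vartheta\leq1\,,
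\]
with a zeroth order term bounded uniformly in $\vartheta$. Thus, for test functions $\zeta$,
\begin{equation}\label{E.Carleman}
\|\mathbf A\zeta\|_{L^2L^2}\leq C_r\|\mathbf A\mathbf L^*\zeta\|_{L^2L^2}\,.
\end{equation}
By density, this holds whenever $\mathbf A\zeta\in H^1_0(0,T;L^2)\cap L^2H^1$. Taking $\vartheta=0$ and using duality, we see that \eqref{E.diag} is solvable in $L^2H^r$. The solution of least norm defines a bounded linear right inverse.

\subsubsection*{Step 3: Smooth solutions} We use the usual Mittag-Leffler argument. Let $\mathcal N_r$ be the kernel of $\mathbf L$ in $L^2H^r$. We claim that $\mathcal N_{r+2}$ is dense in $\mathcal N_{r+1}$ for the norm of $L^2H^r$.

Suppose that $\mathbf g\in L^2H^{-r}$ annihilates $\mathcal N_{r+2}$. Then $\mathbf g$ is the limit in $L^2H^{-r-2}$ of $\mathbf L^*\zeta_n$ for some test functions $\zeta_n$. By \eqref{E.Carleman} and the equation, $\zeta_n$ converges in $L^2H^{-r-2}\cap H_0^1(0,T;H^{-r-3})$ to a solution of $\mathbf L^*\zeta=\mathbf g$. Applying \eqref{E.Carleman} to $\zeta$ and letting $\vartheta\to0$, we get $\zeta\in L^2H^{-r}$, and hence $\zeta\in H^1_0(0,T;H^{-r-1})$. We can now integrate by parts to find $\langle\mathbf g,\mathbf u\rangle=\langle\zeta,\mathbf L\mathbf u\rangle=0$ for all $\mathbf u\in\mathcal N_{r+1}$. This proves the claim.

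If $\mathbf f$ is smooth, the claim lets us choose solutions $\mathbf u_r\in L^2H^{r+1}$ with $\|\mathbf u_{r+1}-\mathbf u_r\|_{L^2H^r}\leq2^{-r}$. Their limit is a solution in $\bigcap_rL^2H^r$, and the equation shows that it is also smooth in $t$. \qed

\section{Proof of Proposition~\ref{P.inverse}}\label{S.inverse}

The parameters are as in \eqref{E.curve}. Let $\Pi$ be the Fourier projection onto the band
\[
k_1\leq|k|\leq k_2\,,\qquad k_1:=\delta^{-5}=\ep_0^{-1/10}\,,\qquad k_2:=\delta^{-1/4}\ep_0^{-1}\,.
\]
Let $\mathcal W$ be the range of $\Pi$ in $L^2(\bS,\R^3)$. This is a finite-dimensional space which does not depend on $a$.

\subsection{Monotonicity}

On the band we write $g=\pd_s\phi$ and $\xi=\pd_s\chi$. By Lemma~\ref{L.symbol}, in the variables $U=(m,\phi,\chi)$ the operator $\cH$ belongs to $\Sigma^1$. Modulo $\Sigma^0$, its symbol is the Hermitian form
\begin{equation}\label{E.symbolU}
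\frac{\nu|k|}\lambda\,\fh_\beta(m,\iota\phi,\iota\chi)\,,\qquad\iota:=\frac{i\sgn k}\nu\,.
\end{equation}

Fix a smooth nondecreasing function $E_*$ on $[0,\infty)$ with $E_*(r)=r$ for $r\leq\frac12$ and $E_*(r)=1$ for $r\geq2$. Set $E(k):=E_*(\delta^{-2}\ep_0|k|)$, and make the change of variables
\begin{equation}\label{E.gauge}
m=e^{aE(D)/2}\tilde m\,,\qquad\phi=e^{-aE(D)/2}\tilde\phi\,,\qquad\chi=\ep^{-1/2}\tilde\chi\,.
\end{equation}
Let $A_a(t)$ be the symmetric operator on $\mathcal W$ defined by $\langle A_a\tilde U,\tilde U\rangle=\langle\cH U,U\rangle$.

\begin{lemma}\label{L.monotone}
If $\ep_0$ is small, then $\pd_aA_a(t)\leq-\ep_0^2$ for all $t\in[0,T]$ and $a\in[0,1]$.
\end{lemma}

\begin{proof}
Differentiating at fixed $\tilde U$, we get
\begin{equation}\label{E.derivative}
\frac1\ep\langle\pd_aA_a\tilde U,\tilde U\rangle
=\langle\pd_\ep\cH\,U,U\rangle-\frac\delta\ep\langle\pd_p\cH\,U,U\rangle+\frac1\ep\big\langle\cH(Em,-E\phi,-\chi),U\big\rangle\,.
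\end{equation}
By the last assertion of Lemma~\ref{L.symbol}, the rule \eqref{E.divide} applies to $\pd_p\cH$ and to the last column of $\cH$. It also applies to their principal parts. Moreover, $E/\ep$ is $O(\delta^{-2})$ in $S^1$, and $\langle\ep k\rangle^2\leq C\delta^{-1/2}$ for $|k|\leq2k_2$.

In this range of $k$, the right-hand side of \eqref{E.derivative} is therefore given by a symbol which is $O(\delta^{-3})$ in $S^2$. Up to an error which is $O(\delta^{-3})$ in $S^1$, its Hermitian part is $\lambda^{-1}\nu^2k^2\,\fd(m,\iota\phi,\iota\chi)$, where
\[
\fd:=E\,\fd_1+(1-E)\,\fd_0-\delta\,\fd_2
\]
and
\begin{align*}
\fd_1(U)&:=\pd_\beta\fh_\beta(U)+\beta^{-1}\Re\fh_\beta\big(U,(m,-\phi,-\chi)\big)\,,\\
\fd_0(U)&:=\pd_\beta\fh_\beta(U)-\beta^{-1}\Re\fh_\beta\big(U,(0,0,\chi)\big)\,,\\
\fd_2(U)&:=\beta^{-1}\pd_p\fh_\beta(U)\,.
\end{align*}
We claim that
\begin{equation}\label{E.claim}
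\fd(U)\leq-c\delta|U|^2\qquad\text{for all }U\in\C^3\text{ and }1\leq|k|\leq2k_2\,.
\end{equation}

Let $\eta:=m\one+\beta\phi v+\beta\chi o$. From the definition of $\fh_\beta$,
\[
\fd_1=\frac{(\pd_\beta h_\beta)(\eta)}\beta+\frac{-h_\beta(\eta)+2\Re h_\beta(\eta,\eta-m\one)+\Re h_\beta(\eta,2m\one-\eta)}{\beta^2}\,,
\]
and the second numerator vanishes. Since $e^{-\beta|y|}/(2\beta)$ is the kernel of $(\beta^2-\pd_y^2)^{-1}$, it follows that
\begin{equation}\label{E.d1}
\fd_1=-2\|F\|_{L^2(\R)}^2\,,\qquad F(y):=\sum_jw_j\eta_j\frac{e^{-\beta|y-y_j|}}{2\beta}\,.
\end{equation}

Suppose first that $\beta\leq\beta_0$, where $\beta_0$ is a small constant independent of $\delta$. The function $F$ solves $F''=\beta^2F$ away from the points $y_j$, and it decays at infinity. Therefore
\[
\|F\|_{L^2}^2\geq c\sum_j|F(y_j)|^2+\frac{|F(y_+)|^2+|F(y_-)|^2}{2\beta}\,.
\]
As $\sum w_j\eta_j=\beta\phi$, we have
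\[
F(y_\pm)=\tfrac12(\phi\pm\gamma m)+O(\beta|U|)\,,\qquad F(y_0)=\tfrac12\phi-Xm+O(\beta|U|)\,.
\]
This yields the two bounds
\begin{align}
\fd_1&\leq-c(|m|^2+|\phi|^2)+C\beta^2|\chi|^2\,,\label{E.d1a}\\
\fd_1&\leq-c|m|^2-c\beta^{-1}(|\phi|^2+|\gamma m|^2)+C\beta|U|^2\,.\label{E.d1b}
\end{align}
In the same range, \eqref{E.fh} and the inequality $\pd_pX>0$ give
\begin{align}
\fd_0&\leq-\tau|m|^2+C(|\phi|+|\gamma m|)|U|+C\beta|U|^2\,,\label{E.d0}\\
\fd_2&\geq c|\chi|^2-C(|m|^2+|\phi|^2)\,.\label{E.d2}
\end{align}
We now distinguish three cases.

\smallskip\noindent\emph{Case 1: $E<1$.} Here $\beta\leq C\delta^2$ and $E/\beta\geq c\delta^{-2}$. By \eqref{E.d1b}, \eqref{E.d0} and Young's inequality,
\[
E\fd_1+(1-E)\fd_0\leq-c(|m|^2+|\phi|^2)+C\delta^2|U|^2\,.
\]
Together with \eqref{E.d2}, this gives \eqref{E.claim} for small $\delta$.

\smallskip\noindent\emph{Case 2: $E=1$ and $\beta\leq\beta_0$.} Since $\fd_1\leq0$, we have $\fd\leq\delta(C_2\fd_1-\fd_2)$ for any constant $C_2\leq1/\delta$. We use \eqref{E.d1a} and \eqref{E.d2}, choosing first $C_2$ large and then $\beta_0$ small. This gives \eqref{E.claim}.

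\smallskip\noindent\emph{Case 3: $\beta\geq\beta_0$.} Now $E=1$, $\beta\leq C\delta^{-1/4}$ and $c|U|\leq|\eta|\leq C\beta|U|$. We have
\[
\|F\|_{L^2}^2=\frac1{4\beta^3}\sum_{i,j}(1+\beta d_{ij})e^{-\beta d_{ij}}\,w_i\eta_i\,\overline{w_j\eta_j}\,.
\]
The matrix $(1+\beta d_{ij})e^{-\beta d_{ij}}$ is a Gram matrix of independent functions, and it tends to the identity as $\beta\to\infty$. Hence $\fd_1\leq-c\beta^{-3}|U|^2\leq-c\delta^{3/4}|U|^2$. Since $|\fd_2|\leq C\beta^{-2}|\eta|^2\leq C|U|^2$, the claim \eqref{E.claim} follows.

\smallskip
Finally, we use the sharp G\aa rding inequality for systems \cite[Theorem~18.1.14 and the remarks after it]{Hormander}. It states that a nonpositive Hermitian symbol $\sigma\in S^2$ satisfies $\Re\langle\sigma(s,D)U,U\rangle\leq|\sigma|\,\|U\|_{H^{1/2}}^2$, where $|\sigma|$ is a fixed seminorm of $S^2$. Using cutoffs, we may replace our symbol by $-\langle k\rangle^2$ for $|k|\leq1$ and $|k|\geq2k_2$ without changing its action on $\mathcal W$. For $U\in\mathcal W$, the right-hand side of \eqref{E.derivative} is then at most
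\[
-c\delta\|U\|_{H^1}^2+C\delta^{-3}\|U\|_{H^{1/2}}^2\leq(-c\delta+C\delta^{-3}k_1^{-1})\|U\|_{H^1}^2\leq-c'\delta\|\tilde U\|_{L^2}^2\,.
\]
As $c'\delta\ep\geq\ep_0^2$, the lemma follows.
\end{proof}

\subsection{Selection of the thickness}

\begin{lemma}\label{L.band}
There is a constant $C$ such that, for every small $\ep_0$, the following holds for some $a\in[0,1]$. For every $f\in L^2H^2$, the equation $\Pi\bL\eta=\Pi f$ has a solution $\eta\in H^1(0,T;\mathcal W)$, linear in $f$, with $\|\eta\|_{L^2H^3}\leq\ep^{-C}\|f\|_{L^2H^2}$.
\end{lemma}

\begin{proof}
By \eqref{E.rows}, the projected equations prescribe the quantities
\[
\pd_t\phi+\Pi\cH_m\,,\qquad\pd_tm+\pd_s\Pi\cH_g\,,\qquad2\ep\,\pd_t\pd_s\chi+\pd_s\Pi\cH_\xi\,.
\]
In the variables \eqref{E.gauge}, they take the form
\[
\mathcal P_a\tilde U:=\mathcal J\pd_t\tilde U+A_a(t)\tilde U=\tilde f\,,\qquad\mathcal J(\tilde m,\tilde\phi,\tilde\chi):=(\tilde\phi,-\tilde m,-2\pd_s\tilde\chi)\,.
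\]
These changes of variables, and the passage between Sobolev norms on $\mathcal W$, cost only fixed powers of $\ep$. The operator $\mathcal J$ is skew and independent of $a$, and its eigenvalues have modulus at least $1$.

We impose the boundary condition $\tilde U(0)=\tilde U(T)$. Then $\mathcal P_a$ is self-adjoint on $L^2(0,T;\mathcal W)$, with compact resolvent and with a domain independent of $a$. Its ordered eigenvalues are Lipschitz functions of $a$. By Lemma~\ref{L.monotone} and the first variation formula \cite{Kato}, each of them decreases at a rate of at least $\ep_0^2$.

Both $\dim\mathcal W$ and $\sup_{a,t}(\|A_a\|+\|\pd_aA_a\|)$ are bounded by a power of $1/\ep_0$. Comparing with the explicit spectrum of $\mathcal J\pd_t$, we see that at most $\ep_0^{-C_3}$ eigenvalues ever meet $[-1,1]$, for some constant $C_3$. The set of $a\in[0,1]$ for which some eigenvalue has modulus less than $\ep_0^{C_3+3}$ thus has measure at most $2\ep_0$. For every other $a$ we have $\|\mathcal P_a^{-1}\|\leq\ep_0^{-C_3-3}$.
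\end{proof}

\subsection{Frequencies outside the band}

\begin{lemma}\label{L.outside}
For every $n$ there is a constant $C_n$ such that the following holds for small $\ep_0$ and all $a\in[0,1]$. If $f\in L^2H^2$ and $\Pi f=0$, there is some $\eta$, linear in $f$, with
\[
\|\eta\|_{L^2H^2}\leq\ep^{-C_n}\|f\|_{L^2H^2}\,,\qquad\|\bL\eta-f\|_{L^2H^2}\leq\ep^n\|f\|_{L^2H^2}\,.
\]
\end{lemma}

\begin{proof}
We treat the low and high frequencies of $f$ separately. Let $l$ be a large even integer.

\smallskip\noindent\emph{Frequencies $|k|<k_1$.} We pass to the variables $(m,g,\xi)$, which costs a factor $1/\ep$ in the source. By \eqref{E.rows}, \eqref{E.divide} and Lemma~\ref{L.symbol}, $\bL$ becomes $\pd_t$ plus an operator in $\Sigma^2$. We expand it in $\ep$ at fixed $p$, as $L_0+\ep L_1+\ep^2L_2+\cdots$. The operator $L_j$ has order $j+2$, and the remainder after $j$ terms is $O(\ep^j)$ in $S^{j+4}$.

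Let $r:=5l+4$. Using Proposition~\ref{P.limit}, we solve successively
\[
L_0W_0=f\,,\qquad L_0W_j=-\sum_{i=1}^jL_iW_{j-i}\quad(1\leq j<l)\,.
\]
By induction, $\|W_j\|_{L^2H^{r-2-5j}}\leq C_l\|f\|_{L^2H^r}\leq C_lk_1^r\|f\|_{L^2L^2}$. The sum $\sum_{j<l}\ep^jW_j$ is thus polynomially bounded in $L^2H^2$. It solves the equation up to an error whose norm in $L^2H^2$ is at most
\[
C_l\,\ep^lk_1^r\|f\|_{L^2L^2}\leq C_l\,\ep^{l/2-1}\|f\|_{L^2L^2}\,.
\]

\smallskip\noindent\emph{Frequencies $|k|>k_2$.} Take an even cutoff $\varphi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and set
\[
(\bL^\sharp\eta)_j:=\pd_t\eta_j+\pd_s\Big(V_j\eta_j-\frac{w_j}\ep K_{jj}\big(1-\varphi(\ep D)\big)\eta_j\Big)\,.
\]
The operators $K_{jj}$ are bounded in $S^{-1}$ and have real principal symbol. The spatial part of $\bL^\sharp$ therefore has symbol $i\sigma_1+\sigma_0$, where $\sigma_1$ is real and
\[
|\pd_s^i\pd_k^j\sigma_r|\leq C_{ij}(\ep^{-1}+|k|)^{r-j}\,,\qquad r=0,1\,.
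\]
By the symbolic calculus, its symmetric part is bounded on $L^2$ uniformly in $\ep$. This remains true after conjugation by any power of $\langle\ep D\rangle$. Hence the solution of $\bL^\sharp\eta=f$ with $\eta(0)=0$ satisfies the energy estimates
\[
\|\langle\ep D\rangle^j\eta\|_{L^2L^2}\leq C_j\|\langle\ep D\rangle^jf\|_{L^2L^2}\,,\qquad j\in\Z\,.
\]
The case $j=2$ bounds $\eta$ in $L^2H^2$.

The difference $\bL-\bL^\sharp$ consists of multiples of $\ep^{-1}\pd_sK_{jj}\varphi(\ep D)$ and of $\ep^{-1}\pd_sK_{ij}$ with $i\neq j$. The interfaces are at distance at least $c\ep$ from each other, so these operators have smooth kernels whose derivatives of order $j$ are $O(\ep^{-2-j})$. Since $\ep k_2\geq\delta^{-1/4}$, we obtain
\[
\|(\bL-\bL^\sharp)\eta\|_{L^2H^2}\leq C_l\,\ep^{-4}\|\langle\ep D\rangle^{-l}\eta\|_{L^2L^2}\leq C_l\,\ep^{-4}\delta^{l/4}\|f\|_{L^2L^2}\,.
\]
In both cases, the lemma follows by taking $l$ large.
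\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.inverse}]
Take $a$ as in Lemma~\ref{L.band}. Given $f\in L^2H^2$, let $\eta^1$ be the solution provided by that lemma, and set $f^1:=f-\bL\eta^1$. Then $\Pi f^1=0$. As $(1-\Pi)\pd_t\eta^1=0$, we have $\|f^1\|_{L^2H^2}\leq\ep^{-C_4}\|f\|_{L^2H^2}$ for a fixed $C_4$.

Let $\eta^2$ be obtained by applying Lemma~\ref{L.outside} to $f^1$, with a fixed $n\geq C_4+1$. The linear map $f\mapsto\eta^1+\eta^2$ is polynomially bounded, and
\[
\|\bL(\eta^1+\eta^2)-f\|_{L^2H^2}\leq\ep\|f\|_{L^2H^2}\,.
\]
A Neumann series turns it into an exact right inverse.
\end{proof}

\section{The case of sheets of positive strength}\label{S.positive}

When $\gamma>0$, the jet is not needed. We use two interfaces $j\in\{-,+\}$, with
\[
w:=(-1,1)\,,\qquad v:=\tfrac12(-1,1)\,,\qquad Y_j:=M+\ep Nv_j\,,
\]
so that $q=1/\ep$ in a single strip of width $\ep N$. This is the layer considered in \cite{Moore78,BS,BP}. We delete $X$, $\xi$, $\chi$ and $p$ everywhere. The identities $\sum w_j=\sum w_jv_j^2=0$ and $\sum w_jv_j=1$ still hold. Three points have to be checked.

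\smallskip\noindent\textbf{The limit system.} The proof of Lemma~\ref{L.limit} gives the same $V_\pm$, $\cF_1$ and $\cF_2$. Thus $L_0$ consists of the first two equations of the previous system, and Proposition~\ref{P.limit} applies to it.

\smallskip\noindent\textbf{The flat layer.} Now $d_{+-}=\gamma$, and \eqref{E.h} gives
\[
h_\beta(\one,\one)=-\tfrac12\gamma^2\beta+O(\beta^2)\,,\qquad h_\beta(\one,v)=\bar P+O(\beta)\,,\qquad h_\beta(v,v)=\tfrac1{2\beta}+O(1)\,.
\]
Hence $\fh_\beta$ is smooth up to $\beta=0$, and Lemma~\ref{L.symbol} holds.

\smallskip\noindent\textbf{Monotonicity.} We have $\fd_2=0$, and \eqref{E.d1} is unchanged. For small $\beta$, we have $\fd_0=O(|U|^2)$ and $F(y_\pm)=\frac12(\phi\pm\gamma m)+O(\beta|U|)$. As $\gamma\geq c>0$, this gives $\fd_1\leq-c|U|^2/\beta$, which proves \eqref{E.claim} in Cases 1 and 2. Case 3 is as before.

\smallskip
The remaining arguments do not depend on the number of interfaces. Mollification preserves the sign of $q$, so the proof of Theorem~\ref{T.main} is complete.

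\begin{proof}[Proof of Corollary~\ref{C.sing}]
Apply Theorem~\ref{T.main} on intervals $[0,T_n]$ with $T_n\uparrow T_*$. Take $\ep_n$ so small that the bound in (iii) is at most $\|f\|_{C^1}/n$. The resulting solutions $\omega_n$ are global, and they converge to the sheet at every $t<T_*$.

If $\gamma^0>0$, we take $\omega_n\geq0$. Then (iii) with $f=1$ bounds $\|\omega_n\|_{L^1}$. Since the Biot--Savart kernel is odd, the usual symmetrization \cite{MB} gives
\[
\Big|\frac{\mathrm d}{\mathrm dt}\int\omega_nf\dd x\Big|\leq C\|f\|_{C^2}\|\omega_n\|_{L^1}^2\,.
\]
The functions $t\mapsto\int\omega_nf\dd x$ are therefore uniformly Lipschitz, and their convergence extends to $t=T_*$.
\end{proof}

\appendix
\section{The velocity of a contour}

For $G=\frac1{2\pi}\log|x-x'|$, it is classical that contour dynamics is an ordinary differential equation in a Banach space \cite[Section~8.3]{MB}. We record the version used in Section~\ref{S.solve}.

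\begin{lemma}\label{L.contour}
The map $\cU$ is of class $C^2$ from the ball of radius $\ep^2$ about $Z(\cdot,t)$ in $H^2$ into $H^2$. Its first two derivatives are $O(\ep^{-C})$, uniformly in $t$.
\end{lemma}

\begin{proof}
We may work in the original coordinates. For a smooth function $b(x,x')$, near the diagonal we have
\begin{align*}
\nabla_x\big(b\log|x-x'|\big)&=-\nabla_{x'}\big(b\log|x-x'|\big)+(\nabla_xb+\nabla_{x'}b)\log|x-x'|\,,\\
b\log|x-x'|&=\Div_{x'}\big(\tilde b\,(x'-x)\log|x-x'|\big)-\tilde b\,,
\end{align*}
where $\tilde b:=\int_0^1b(x,x+r(x'-x))\,r\dd r$. We cut off near the diagonal and apply the divergence theorem. This writes $\ep u(x)$ as a sum, over the interfaces $\zeta$, of integrals
\[
\int\big(A_1(x,\zeta(\alpha'))\log|x-\zeta(\alpha')|+B_1(x,\zeta(\alpha'))\big)\,\zeta'(\alpha')\dd\alpha'
\]
with smooth matrices $A_1,B_1$. When $x$ runs over a different interface, the kernel is smooth and its derivatives are bounded by powers of $1/\ep$.

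It remains to take $x=\zeta(\alpha)$ and $\alpha'=\alpha+h$ with $|h|$ small, and to bound the $\alpha$-derivative of the integral in $H^1$. The terms that contain an undifferentiated logarithm have integrands which are $O(|\log|h||)$ in $H^1$. The only other singular term has the form
\[
\mathrm{p.v.}\int Q\big(\zeta(\alpha),\zeta'(\alpha),\Delta_h(\alpha)\big)\frac{\mathrm dh}h\,,
\]
where $Q$ is smooth and
\[
\Delta_h:=\Big(\zeta(\cdot+h)-\zeta\,,\ \frac{\zeta(\cdot+h)-\zeta}h-\zeta'\,,\ \zeta'(\cdot+h)-\zeta'\Big)\,.
\]
Note that $\|\Delta_h\|_{L^\infty}\leq C|h|^{1/2}$ and $\|\Delta_h\|_{H^1}\leq C$.

We expand $Q$ about $\Delta_h=0$. The constant term integrates to zero. The linear terms are bounded Fourier multipliers applied to $\zeta'$, times coefficients in the algebra $H^1$. The quadratic remainder is $O(|h|^{1/2})$ in $H^1$, so its integral converges. The derivatives of any order with respect to $\zeta$ have the same structure, with the directions of differentiation as additional arguments, and they obey the same bounds.
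\end{proof}

\end{document}
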